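\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The lifetime of the mean-field approximation in the Nelson model\\ and the onset of kinetic behavior}
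\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider $N$ bosons coupled with strength $N^{-1/2}$ to a massive quantized scalar field with ultraviolet cutoff. The known derivations of the Schr\"odinger-Klein-Gordon equations from this model control times up to order $\log N$. For every condensate that scatters under these equations, we determine the evolution of the one-particle density matrix up to arbitrary multiples of $N$. The mean-field approximation holds for all times $o(N)$ and fails at $t=N\tau$ for every $\tau>0$. On the latter scale the condensate evolves with a complex self-energy, and the phase space distribution of the particles solves the linear Boltzmann equation of spontaneous emission. There is no smallness condition on the data, the boson mass or the cutoff. The proof shows that a dispersed particle decouples from an arbitrary state of the other particles and the field, provided that this state has energy of order $N$.
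\end{abstract}

\noindent\textbf{MSC class:} 35Q40, 81T10, 82C10, 82C40

\section{Introduction}

If $N$ bosons in a common orbital are coupled with strength $N^{-1/2}$ to a quantized field in a coherent state, the field behaves classically for large $N$. The many-body state $\Psi_{N,t}$ is then described by a one-particle wave function $\varphi_t$ and a classical mode function $\alpha_t$. For the Nelson model this pair solves the Schr\"odinger-Klein-Gordon equations. Leopold and Pickl \cite{LP} proved this with an error bound of the form $N^{-1/2}e^{Ct}$, which is informative up to times of order $\log N$. Later work has strengthened the topology and removed the ultraviolet cutoff, but has not extended the time scale. Two basic questions remain. For how long may the quantized field be replaced by a classical one? And which equation takes over afterwards?

We answer both questions for condensates that expand, in the sense that $\varphi_t$ approaches a free wave $e^{it\Delta}\varphi_+$. The evolution has two stages:
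\[
\Psi_{N,0}\ \xrightarrow[\ 1\ll t\ll N\ ]{\text{Schr\"odinger-Klein-Gordon}}\ e^{it\Delta}\varphi_+\ \xrightarrow[\ t=N\tau\ ]{\text{linear Boltzmann}}\ f_\tau(X,p).
\]
The second stage is driven by vacuum fluctuations, which a classical field does not have. They shift the energy of each particle by an amount of order $1/N$, and they make fast particles emit bosons at a rate of order $1/N$. The scattering state of the classical equations becomes the initial datum of the kinetic equation.

At times of order $N$, a positive fraction of the particles may have left the condensate, and the field then contains of order $N$ incoherent bosons. An expansion around the condensate is no longer available. We instead follow one tagged particle and treat the remaining particles and the field as an environment whose dynamics is never computed.

\section{Setting of the problem}

We use the model of \cite{LP} with boson mass $m>0$ and cutoff $\Lambda>0$, both arbitrary and fixed. Let $\hh=L^2(\R^3)$ and let $\cF$ be the bosonic Fock space over $\hh$. We write $\Omega$ for the vacuum, $\cN$ for the number operator, $a(f)=\int\overline{f(k)}a(k)\,dk$ and $W(f)=e^{a^*(f)-a(f)}$. Put $\lambda=N^{-1/2}$ and
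\[
\omega(k)=\sqrt{k^2+m^2},\qquad \eta(k)=\frac{1_{|k|\le\Lambda}}{(2\pi)^{3/2}\sqrt{2\omega(k)}},\qquad \eta_x(k)=e^{-ikx}\eta(k).
\]
On $L^2(\R^{3N})\otimes\cF$ the Nelson Hamiltonian is
\begin{equation}
H_N=\sum_{j=1}^N\Big(-\Delta_j+\lambda a(\eta_{x_j})+\lambda a^*(\eta_{x_j})\Big)+H_f,\qquad H_f=\dG(\omega).
\end{equation}
It is self-adjoint on the domain of the free Hamiltonian. We set $\Psi_{N,t}=e^{-itH_N}\Psi_{N,0}$ and denote by $\gamma_{N,t}$ the reduced density matrix of the first particle.

With $\Phi_\alpha(x)=2\Re\la\eta_x,\alpha\ra$, the Schr\"odinger-Klein-Gordon equations read
\begin{equation}\label{SKG}
i\partial_t\varphi_t=(-\Delta+\Phi_{\alpha_t})\varphi_t,\qquad
i\partial_t\alpha_t=\omega\alpha_t+\int|\varphi_t(x)|^2\eta_x\,dx .
\end{equation}
They conserve $\|\varphi_t\|$ and the energy $\mathcal E=\|\nabla\varphi\|^2+\|\omega^{1/2}\alpha\|^2+\la\varphi,\Phi_\alpha\varphi\ra$. Hence $\|\alpha_t\|$ is bounded in time, and so is every derivative of $\Phi_{\alpha_t}$ in $L^2\cap L^\infty$. The nonlinearity is locally Lipschitz on $H^2\oplus L^2_1$, where $L^2_1=\{\alpha:\omega\alpha\in\hh\}$. By Gr\"onwall's lemma, \eqref{SKG} is globally well-posed in this space.

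Deviations from \eqref{SKG} are measured by $\beta=\beta^a+\beta^b$, where
\[
\beta^a(t)=1-\la\varphi_t,\gamma_{N,t}\varphi_t\ra,\qquad
\beta^b(t)=N^{-1}\big\|\cN^{1/2}W^*(\sqrt N\alpha_t)\Psi_{N,t}\big\|^2 .
\]

\section{Main result}

\begin{definition}
Initial data are called admissible if $(\varphi_0,\alpha_0)\in H^2\oplus L^2_1$ with $\|\varphi_0\|=1$, the vectors $\Psi_{N,0}\in\mathcal D(\cN)\cap\mathcal D(\cN H_N)$ are normalized and symmetric in the particles, and
\[
\lim_{N\to\infty}\beta(0)=0,\qquad \sup_N N^{-1}\la\Psi_{N,0},H_N\Psi_{N,0}\ra<\infty .
\]
\end{definition}

For such data, Lemmas 7.1 and 8.4 of \cite{LP} give
\begin{equation}\label{LPbound}
\beta^a(t)\le\Tr\big|\gamma_{N,t}-|\varphi_t\ra\la\varphi_t|\big|\le\sqrt{8\beta^a(t)},\qquad \beta(t)\le e^{Ct}\big(\beta(0)+N^{-1}\big).
\end{equation}
For $\psi\in L^1\cap L^2$ we have $|\partial_t\la e^{it\Delta}\psi,\varphi_t\ra|\le\|\Phi_{\alpha_t}\|\,\|e^{it\Delta}\psi\|_\infty\le Ct^{-3/2}$. The following limits therefore exist for every solution.

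\begin{definition}
Let $\varphi_+$ be the weak limit of $e^{-it\Delta}\varphi_t$ as $t\to\infty$, and let
\[
d_+=\lim_{t\to\infty}\|\varphi_t-e^{it\Delta}\varphi_+\|=(1-\|\varphi_+\|^2)^{1/2}.
\]
The solution scatters if $d_+=0$. It scatters in energy if, for some $\alpha_+$,
\[
\|\varphi_t-e^{it\Delta}\varphi_+\|_{H^1}+\|\omega^{1/2}(\alpha_t-e^{-it\omega}\alpha_+)\|\to0 .
\]
\end{definition}

A particle of momentum $p$ that emits a boson of momentum $k$ changes the free energy by $\epsilon(p,k)=(p-k)^2+\omega(k)-p^2$. Define the self-energy and the collision operator
\begin{equation}
\Sigma(p)=-\int\frac{\eta(k)^2\,dk}{\epsilon(p,k)-i0},\qquad
(Kg)(p)=2\pi\int\eta(k)^2\,\delta(\epsilon(p,k))\,g(p-k)\,dk .
\end{equation}
The function $\Sigma$ is continuous (Lemma \ref{selfenergy}). The emission rate is
\[
R(p)=(K1)(p)=-2\Im\Sigma(p)=\frac1{8\pi|p|}\int_0^\Lambda\frac{r}{\omega(r)}\,1_{r^2+\omega(r)<2|p|r}\,dr .
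\]
It is bounded, and it is positive exactly for $|p|>p_c=\min_{0<r\le\Lambda}(r^2+\omega(r))/(2r)$. Let $f_\tau$ be the measure solving the linear Boltzmann equation
\begin{equation}\label{Boltz}
(\partial_\tau+2p\cdot\nabla_X)f_\tau=K^*f_\tau-Rf_\tau,\qquad f_0=\delta(X)\,|\widehat\varphi_+(p)|^2 .
\end{equation}
That is, $f_\tau$ is obtained from $f_0$ by the Markov process in which $X$ moves with velocity $2p$ and $p$ jumps to $p-k$ at rate $2\pi\eta(k)^2\delta(\epsilon(p,k))\,dk$. As an operator, $p$ stands for $-i\nabla$.

\begin{theorem}\label{main}
Let the initial data be admissible. Let $t_N\to\infty$ with $t_N/N\to\tau\in[0,\infty)$, and put $\phi_N=e^{it_N\Delta}e^{-i\tau\Sigma(p)}\varphi_+$. Then
\begin{equation}\label{main1}
\limsup_{N\to\infty}\big\|\gamma_{N,t_N}-|\phi_N\ra\la\phi_N|\big\|_{\rm op}\le2d_+ .
\end{equation}
Moreover, for all $\xi\in\R^3$ and all bounded continuous $g$,
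\begin{equation}\label{main2}
\limsup_{N\to\infty}\Big|\Tr\big(e^{i\xi x/N}g(p)\gamma_{N,t_N}\big)-\int e^{i\xi X}g(p)\,df_\tau(X,p)\Big|\le2d_+\|g\|_\infty .
\end{equation}
In particular, if the solution scatters, the Wigner function of $\gamma_{N,t_N}$ in the variables $(X,p)=(x/N,p)$ converges weakly to $f_\tau$. The largest eigenvalue of $\gamma_{N,t_N}$ then converges to $\int e^{-\tau R(p)}|\widehat\varphi_+(p)|^2dp$, and all other eigenvalues tend to zero.
\end{theorem}

\begin{corollary}\label{cor}
Let the initial data be admissible and let the solution scatter.
\begin{itemize}
\item[(a)] For every sequence $0\le t_N=O(N)$,
\[
\Tr\big|\gamma_{N,t_N}-|\varphi_{t_N}\ra\la\varphi_{t_N}|\big|\to0\quad\text{if and only if}\quad t_N=o(N).
\]
\item[(b)] Suppose that the solution scatters in energy and that $N^{-1}\la\Psi_{N,0},H_N\Psi_{N,0}\ra\to\mathcal E$. Then the field also remains classical: $\sup_{0\le t\le t_N}\beta(t)\to0$ whenever $t_N=o(N)$.
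\end{itemize}
\end{corollary}

\begin{remark}
The states $\varphi_0^{\otimes N}\otimes W(\sqrt N\alpha_0)\Omega$ are admissible and have energy $N\mathcal E$. Solutions that scatter in energy exist for a dense set of normalized $\varphi_+$ and a dense set of $\alpha_+$ of any size. Both facts are discussed in Section \ref{initial}.
\end{remark}

\begin{remark}
If the solution scatters and $\widehat\varphi_+$ is supported in $|p|\le p_c$, condensation remains complete on the scale $N$, but the orbital is no longer the one predicted by \eqref{SKG}. For every other scattering solution a macroscopic part of the condensate is lost. The theorem gives no rate of convergence, and it does not describe the non-scattering part of a solution with $d_+>0$. The proof needs $m>0$ and $\Lambda<\infty$.
\end{remark}

\section{Comparison with the literature}

The mean-field limit of the Nelson model with cutoff was proved by Falconi \cite{F}, Ammari and Falconi \cite{AF1}, and Leopold and Pickl \cite{LP}. Bogoliubov theory and higher corrections were obtained in \cite{FLMP}, the renormalized model was treated in \cite{AF2,FLLM}, and the Pauli-Fierz model in \cite{LP2}. These results hold for fixed times or have error bounds that grow at least exponentially in time. For confined particles, Ammari, Falconi and Olivieri \cite{AFO} studied the classical limit of the asymptotic fields, and Chen and Mezher \cite{ChM} studied resonance cascades in a mean-field model. We are not aware of an earlier result that follows the mean-field Nelson dynamics to the time at which \eqref{SKG} breaks down.

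For bosons with pair interactions, dispersion leads to estimates that are uniform in time \cite{DL,NRS}. Near a stationary condensate on the torus, an error that grows linearly in time was obtained in \cite{BBM}. Corollary \ref{cor} shows that uniformity in time is false in the Nelson model for every scattering solution.

For a single particle, the linear Boltzmann equation was derived by Spohn \cite{S} and by Erd\H os and Yau \cite{EY} in a random potential, and by Erd\H os \cite{E} in a thermal phonon field. Radiative corrections to the dispersion of a single particle were derived, in a different scaling, by C\'ardenas and Mitrouskas \cite{CM}. The resummation of immediate reabsorptions and the recollision estimate in Section \ref{kinetic} follow ideas of \cite{EY,E}. In those works the unperturbed environment is Gaussian. Here it is an interacting system of which only an energy bound is known.

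The map $I$ below is the identification operator of scattering theory \cite{HS,DG}. In Section \ref{contr} we use a splitting according to the distance from the energy shell, as in \cite{B}, an angular decomposition like the one used for the Zakharov system in \cite{BH}, and Kato's smoothing inequality \cite{K}.

\section{Notations}

We write $x=x_1$, $\la y\ra=(1+y^2)^{1/2}$ and
\[
D(E)=(|E|+N^{-1})^{-1},\qquad \cM=1+\cN/N .
\]
In Sections \ref{strategy} to \ref{timeder} the following objects are fixed:
\begin{itemize}
\item numbers $T\ge1$, $b\ge2$, $\bar E\ge1$ and $0<\delta<1$;
\item a function $\psi$ with $\|\psi\|\le1$ and $\widehat\psi\in C_c^\infty(\R^3)$;
\item an integer $n_0$ that depends only on $\operatorname{supp}\widehat\psi$ (Lemma \ref{ladder}), and a closed ball $\BB$ about the origin that contains the $(n_0+1)\Lambda$-neighborhood of this support;
\item a function $\Sigma_\delta\in C_c^\infty(\R^3)$ with $\Im\Sigma_\delta\le0$ and $|\Sigma_\delta-\Sigma|\le\delta$ on $\BB$. We obtain it by cutting off and mollifying $\Sigma$, so it is bounded uniformly in $\delta$.
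\end{itemize}
We consider intervals $J=[t_0,t_1]$ with
\begin{equation}
N^{1/4}\le t_0<t_1\le\min(bt_0,TN).
\end{equation}
The relation $A\lesssim B$ means $A\le CB$, and $A\prec B$ means $A\le C(\log N)^CB$. These constants, and all terms $o(1)$, may depend on the fixed objects but are uniform in $J$. Constants called $C_0$ depend only on $\psi$ and $T$. Dependence on $m$ and $\Lambda$ is not displayed.

\section{The strategy}\label{strategy}

We separate the first particle from its environment:
\begin{gather*}
H_N=p^2+\lambda a(\eta_x)+\lambda a^*(\eta_x)+H_e,\\
H_e=-\sum_{j\ge2}\Delta_j+H_f+\sqrt N\big(a(\rho)+a^*(\rho)\big),\qquad \rho=\frac1N\sum_{j\ge2}\eta_{x_j}.
\end{gather*}
The particle and $n$ labelled bosons are described in $\cK_n=L^2(\R^3_x)\otimes\hh^{\otimes n}$. For $v\in\cK_n$ let $\|v\|_\infty=\sup_x\|v(x)\|$, and let $\la f|_iv$ be the integral of $v$ against $\overline{f(k_i)}$. Emission and absorption are given by $(c^*v)(x)=v(x)\otimes\eta_x$ and $(c_iv)(x)=\la\eta_x|_iv(x)$.

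\begin{definition}
On $\cK_n$ let $h=p^2+\lambda^2\Sigma_\delta(p)+\sum_i\omega(k_i)$ and $U(t)=e^{-ith}$. The emission amplitudes are
\begin{equation}\label{un}
u_0(t)=U(t)\psi,\qquad u_n(t)=-i\lambda\int_{t_0}^tU(t-s)c^*u_{n-1}(s)\,ds\quad(1\le n\le n_0).
\end{equation}
For $v\in\cK_n$ and a vector $\Xi$ of the environment, which may depend on $x$, let
\[
I(v,\Xi)(x)=\int v(x,k_1,\dots,k_n)\,a^*(k_1)\cdots a^*(k_n)\,\Xi(x)\,dk .
\]
\end{definition}

The operators $U(t)$ are uniformly bounded for $|t|\le TN$, and all $u_n$ have particle momentum in $\BB$. The central statement is that the particle emits as it would in the vacuum.

\begin{proposition}\label{dec}
Let $\Xi_t=e^{-itH_e}\Xi_0$, where $\|\Xi_0\|\le1$ and $\Xi_0$ lies in the spectral subspace $H_e\le\bar EN$. Then, uniformly in $\Xi_0$,
\[
\Big\|e^{-i(t_1-t_0)H_N}\big(u_0(t_0)\otimes\Xi_{t_0}\big)-\sum_{n=0}^{n_0}I(u_n(t_1),\Xi_{t_1})\Big\|\le CN^{-1/3000}+\big(C_0\delta+o(1)\big)\sqrt{t_1/N}.
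\]
\end{proposition}

The environment may contain of order $N$ bosons, so each creation operator in $I$ may have size $\sqrt N$. The following norms measure this Bose enhancement.

\begin{definition}
Let $v\in\cK_n$ and $\emptyset\ne S\subset\{1,\dots,n\}$. For each $i\in S$ take a copy $\cF_i$ of $\cF$, with operators $a_i(k)$ and $\cM_i$. For $\Theta\in\bigotimes_{i\in S}\cF_i$ put
\[
C_S(v,\Theta)=\int v(x,k)\prod_{i\in S}a_i(k_i)\,\Theta\ \prod_{i\in S}dk_i .
\]
This is a vector-valued $L^2$ function of $x$ and $(k_i)_{i\notin S}$. The contraction norm $\|v\|_S$ is the best constant in $\|C_S(v,\Theta)\|\le\|v\|_S\|\prod_{i\in S}\cM_i^{1/2}\Theta\|$. We set $\|v\|_*=\max_S\|v\|_S$, and $\|v\|_*=0$ if $n=0$.
\end{definition}

The proof has three steps.
\begin{enumerate}
\item We show that $\|u_n(t)\|_*\prec1/t_0$. Thus the emitted bosons have little overlap with any state of order $N$ bosons.
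\item This bound suggests that the particle and its bosons disturb the environment at the rate $1/t_0$, which is too large on an interval of length $t_0$. We gain a power of $N$ by removing the particle and its bosons from the regions where the environment is concentrated. These regions have small volume in every configuration, and the cutoffs vary slowly. This proves Proposition \ref{dec}.
\item We use \eqref{LPbound} up to a large fixed time and Cook's method up to $N^{1/4}$. Then we apply Proposition \ref{dec} on dyadic intervals up to a small multiple of $N$, and once more up to $N\tau$.
\end{enumerate}

\section{Relation to reduced density matrices}

For a single Fock space let $a_S(v)=\int\overline{v(x,k)}\prod_{i\in S}a(k_i)\,dk_i$. In particular $a_\emptyset(v)\Xi=\bar v\otimes\Xi$.

\begin{lemma}\label{norms}
Let $v\in\cK_n$ and $S\ne\emptyset$.
\begin{itemize}
\item[(a)] If a bounded operator $B$ acts on the variables $(x,(k_i)_{i\notin S})$, or on a single $k_i$, then $\|Bv\|_S\le\|B\|\,\|v\|_S$.
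\item[(b)] $\|a_S(v)\Xi\|\lesssim\|v\|_S\|\cM^{n/2}\Xi\|$.
\item[(c)] $\|\la f|_iv\|+\|\la f|_iv\|_*\lesssim\lambda\|f\|\,\|v\|_*$. If $B$ acts on $k_i$, then $\|Bv\|\lesssim\lambda\|B\|_{\rm HS}\|v\|_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is clear unless $B$ acts on $k_i$ with $i\in S$. The second quantization $\Gamma(V)$ of an isometry $V$ is an isometry. It preserves the total number of bosons and satisfies $a(f)\Gamma(V)=\Gamma(V)a(V^*f)$. For $\|B\|\le1$, choose an isometry $V:\hh\to\hh\oplus\hh$ whose first component is the transpose of $B$. Then $\Gamma(V)C_S(Bv,\Theta)=C_S(v,\Gamma(V)\Theta)$, where the second Fock space is a spectator. This proves (a). Part (b) follows in the same way from $Vf=|S|^{-1/2}(f,\dots,f)$ and complex conjugation.

For (c), let $\|f\|=1$ and put the $i$-th Fock space in the state $W(\sqrt N\bar f)\Omega$. On this state $a_i(k)$ acts as $\sqrt N\,\overline{f(k)}$, and $\cM_i$ has expectation $2$. This gives the first claim. The second follows from the singular value decomposition of $B$.
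\end{proof}

\begin{lemma}\label{wick}
With a constant that depends only on $n$,
\begin{equation}\label{wick1}
\|I(v,\Xi)\|^2\le C_n\sum_{S\subset\{1,\dots,n\}}\int\|a_S(v(x))\Xi(x)\|^2dx .
\end{equation}
Suppose that $\Xi$ does not depend on $x$, that $\|\cM^{n_0}\Xi\|\lesssim1$, and that $\|v_n\|+\|v_n\|_*\lesssim1$ for $n\le n_0$. Let $\gamma_n$ be the reduced density matrix of the particle in $I(v_n,\Omega)$, and $\gamma$ the one in $\sum_nI(v_n,\Xi)$. Then
\[
\Tr\Big|\gamma-\|\Xi\|^2\sum_n\gamma_n\Big|\lesssim\max_n\|v_n\|_* .
\]
\end{lemma}

\begin{proof}
Let $O$ be a bounded operator acting on $x$, and let $\Xi$ be independent of $x$. Normal ordering writes $\la I(v,\Xi),O\,I(v',\Xi)\ra$ as a sum of terms $\la a_{S'}(v')\Xi,O^T\pi\,a_S(v)\Xi\ra$. Here $O^T$ is the transpose, and $\pi$ is a bijection between the variables outside $S$ and those outside $S'$. The terms with $S=S'=\emptyset$ add up to $\|\Xi\|^2\la I(v,\Omega),O\,I(v',\Omega)\ra$. The other terms are estimated by Schwarz's inequality and Lemma \ref{norms}(b). This proves the second claim. The same expansion at fixed $x$ gives \eqref{wick1}.
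\end{proof}

\section{Estimates on the emission amplitudes}

\subsection{Preliminary estimates}

In this section $|k|\le\Lambda$, and all particle momenta lie in a fixed bounded set.

Let $f(k)=(p-k)^2+\omega(k)-E$. Its Hessian is at least $2$. On any plane, in polar coordinates about the minimum of $f$, we therefore have $\partial_rf\ge2r$. So the image of planar Lebesgue measure under $f$ has density at most $\pi$. Slicing the ball $|k|\le\Lambda$ into planes, we see that the image of $dk$ has bounded density, and that
\begin{equation}\label{dos}
\int D(f)^2dk\lesssim N,\qquad \int D(f)\,dk\prec1,\qquad \int D(f)D(f+\ell)\,dk\prec\frac{\la E\ra^{-2}}{|\nabla\ell|}
\end{equation}
for affine functions $\ell$ with bounded coefficients. For the last bound one slices along the level sets of $\ell$.

Fix $\sigma_0=m^2/(6\omega(\Lambda))$ and let $|\sigma|\le2\sigma_0$. If $|\epsilon(p,k)|>3\sigma_0$, then $D(\epsilon+\sigma)\lesssim1$. Otherwise we call $(p,k)$ resonant. In that case $2p\cdot k\ge m/2$, so $|p|\gtrsim1$ and $|k|\gtrsim1$. With $k=r\hat k$ and $|\hat k|=1$ we have
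\begin{equation}\label{z}
\epsilon(q+k,k)+\sigma=2r\big(z(r)-q\cdot\hat k\big),\quad z(r)=\frac{\sigma+\omega-r^2}{2r},\quad -z'(r)=\frac{\sigma+m^2/\omega+r^2}{2r^2}\gtrsim\frac1{r^2}.
\end{equation}
Integrating in $r$, respectively in $p\cdot\hat k$, we get
\begin{equation}\label{dos2}
\sup_q\int D(\epsilon(q+k,k)+\sigma)^2dk+\sup_k\int D(\epsilon(p,k)+\sigma)^2dp\lesssim N .
\end{equation}

\begin{lemma}\label{selfenergy}
For real $g\in C_b^\infty$, the limit $\Sigma^g(p)=-\int\eta^2g(p-k)(\epsilon(p,k)-i0)^{-1}dk$ exists, is continuous and satisfies $-2\Im\Sigma^g=Kg$. Moreover, uniformly on bounded sets of $p$,
\[
\Sigma_N^g(p,\sigma):=\int\frac{\eta(k)^2g(p-k)\,dk}{\sigma+i/N-\epsilon(p,k)-\lambda^2\Sigma_\delta(p-k)}\ \longrightarrow\ \Sigma^g(p)\qquad(N\to\infty,\ \sigma\to0).
\]
\end{lemma}

\begin{proof}
For $p^2\le m/2$ we have $\epsilon\ge m/2$, and the claims are clear. For $p^2\ge m/4$ write
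\[
\Sigma_N^g=-i\int_0^\infty e^{is\sigma-s/N}\int\eta^2g(p-k)\,e^{-is\lambda^2\Sigma_\delta(p-k)}e^{-is\epsilon(p,k)}\,dk\,ds .
\]
In polar coordinates about $p$ we have $\epsilon=r^2+\omega(r)-2|p|ry$ with $y\in[-1,1]$. An integration by parts in $y$ gains a factor $(s|p|r)^{-1}$. The resulting amplitudes and their $r$-derivatives are $O((1+s/N)^2(1-y^2)^{-1/2})$. Van der Corput's lemma in $r\in[0,\Lambda]$ gains a further factor $s^{-1/2}$. Hence the $k$-integral is $O(\la s\ra^{-3/2}(1+s/N)^2)$.

Without $\Sigma_\delta$ the same argument gives $O(\la s\ra^{-3/2})$. Existence, continuity and convergence now follow by dominated convergence. The imaginary part is computed by integrating in $y$ first.
\end{proof}

\subsection{Reabsorption and the kinetic limit}\label{kinetic}

\begin{lemma}\label{ladder}
One can choose $n_0$ such that the following holds for $t\in J$.
\begin{itemize}
\item[(a)] $\|u_n(t)\|\le C_0(t_1/N)^{n/2}$ for $n\le n_0$, and $\|u_{n_0}(t)\|\prec N^{-2}$.
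\item[(b)] For $n<n_0$ and fixed real $g\in C_b^\infty$,
\[
\int_J\Big\|\lambda\sum_{i=1}^{n+1}c_ig(p)u_{n+1}(t)-\lambda^2\Sigma^g(p)u_n(t)\Big\|\,dt\le o(1)\sqrt{t_1/N}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use the total momentum $P$ as a variable and put $E_j=(P-k_1-\dots-k_j)^2+\sum_{i\le j}\omega(k_i)$. Expand $e^{-i(t-s)\lambda^2\Sigma_\delta}$ in \eqref{un} into its power series. The image of $\eta^2dk_n$ under $E_n$ has bounded density. Plancherel's theorem in $s$ therefore gives $\|u_n(t)\|^2\le C_0\lambda^2\int_{t_0}^t\|u_{n-1}(s)\|^2ds$. This proves the first bound in (a).

Let $\tilde u_n(E)=\int_{t_0}^\infty e^{i(E+i/N)(t-t_0)}u_n(t)\,dt$. Then $\tilde u_n=\lambda(E+i/N-h)^{-1}c^*\tilde u_{n-1}$ for $n\ge1$. Since $\Im\Sigma_\delta\le0$,
\begin{equation}\label{lap}
|\tilde u_n(E)|\lesssim|\widehat\psi(P)|\,D(E-E_0)\prod_{j=1}^n\lambda\eta(k_j)D(E-E_j).
\end{equation}
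By \eqref{dos}, the $j$-th factor has bounded norm in $L^2(dk_j)$. Hence $\int\|\tilde u_n\|^2dE\lesssim N$. For $n\ge1$, Fourier inversion gives $|u_n(t)|\lesssim\int|\tilde u_n(E)|\,dE$ on $J$.

Let $E_*$ bound $E_1,\dots,E_4$ on the support of \eqref{lap}, and choose $n_0$ with $(n_0-3)m\ge E_*+2$. Take $n=n_0$. If $E\ge E_*+1$, the first four factors of the product have norm $O(\lambda/\la E\ra)$. If $E<E_*+1$, the last four have this norm, because $E_j\ge jm$. Minkowski's inequality at fixed $P$ gives $\|u_{n_0}\|\prec\lambda^4$.

For (b), first let $i\le n$. Insert \eqref{lap} and take the $L^2$ norm in $k_{i+2},\dots,k_{n+1}$ under the integrals over $E$ and $k_i$. The difference $E_{i+1}-E_i$ is affine in $k_i$, with gradient $2k_{i+1}$. By \eqref{dos},
\[
\int D(E-E_i)D(E-E_{i+1})\,dk_i\prec\la E\ra^{-2}|k_{i+1}|^{-1}.
\]
This is square integrable in $k_{i+1}$. Taking the remaining norms and integrating over $E$, we obtain $\|\lambda c_ig(p)u_{n+1}\|\prec\lambda^3$, which suffices.

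The remaining difference $\lambda c_{n+1}g(p)u_{n+1}-\lambda^2\Sigma^gu_n$ has Laplace transform
\[
\lambda^2\big(\Sigma_N^g(p,E-E_n)-\Sigma^g(p)\big)\tilde u_n(E).
\]
On $|E-E_n|\le N^{-1/4}$ the bracket is $o(1)$ by Lemma \ref{selfenergy}. On the complement it is $\prec1$, and there \eqref{lap} shows that the squared $L^2$ norm of $\tilde u_n$ in all variables is $O(N^{1/2})$. By Plancherel's theorem the difference is $o(\lambda)$ in $L^2(J)$. Schwarz's inequality finishes the proof.
\end{proof}

Emission decreases $|p|$, so $K$ is a bounded operator on $C(\BB)$. The same holds for $\cL_\delta=2i\xi\cdot p+2\Im\Sigma_\delta+K$.

\begin{lemma}\label{kin}
Let $t_0=\tau_0N$ and $t_1/N\to\tau>\tau_0>0$. Put $\psi_n=I(u_n,\Omega)$. Then, for $g\in C(\BB)$,
\[
\sum_n\la\psi_n(t_1),e^{i\xi x/N}g(p)\psi_n(t_1)\ra\ \longrightarrow\ \int|\widehat\psi|^2\,e^{\tau_0(\cL_\delta-K)}e^{(\tau-\tau_0)\cL_\delta}g\ dp .
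\]
\end{lemma}

\begin{proof}
Let $M_s(g)$ be the sum on the left at time $Ns$, so that $|M_s(g)|\le C_0\|g\|_\infty$. Let $g$ be real and smooth, and let $O=e^{i\xi x/N}g(p)$. With $\psi_{-1}=0$, equation \eqref{un} gives
\begin{align*}
\partial_t\la\psi_n,O\psi_n\ra={}&i\big\la\psi_n,\big([p^2,O]+\lambda^2\overline{\Sigma_\delta}\,O-\lambda^2O\Sigma_\delta\big)\psi_n\big\ra\\
&+i\lambda\la\psi_{n-1},a(\eta_x)O\psi_n\ra-i\lambda\la a(\eta_x)O^*\psi_n,\psi_{n-1}\ra .
\end{align*}
The operator $e^{i\xi x/N}$ commutes with $a(\eta_x)$. On bounded momenta it commutes with continuous functions of $p$ up to $o(1)$. Also $O^*=e^{-i\xi x/N}g(p)+O(1/N)$. By Lemma \ref{ladder}(b) and $i(\Sigma^g-\overline{\Sigma^g})=Kg$, the second line equals $\lambda^2\la\psi_{n-1},e^{i\xi x/N}(Kg)(p)\psi_{n-1}\ra$, up to an error that is $o(1)$ in $L^1(J)$.

We sum over $n$ and use $\|\psi_{n_0}\|\to0$. This gives, uniformly in $s$,
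\[
M_s(g)=M_{\tau_0}(g)+\int_{\tau_0}^sM_{s'}(\cL_\delta g)\,ds'+o(1).
\]
By linearity and density this holds for each $g\in C(\BB)$. Iteration yields $M_s(g)=M_{\tau_0}(e^{(s-\tau_0)\cL_\delta}g)+o(1)$. At time $t_0$ only $u_0=U(t_0)\psi$ is present, and therefore $M_{\tau_0}(g)\to\int|\widehat\psi|^2e^{\tau_0(\cL_\delta-K)}g\,dp$.
\end{proof}

\subsection{Control of the contraction norms}\label{contr}

For $n\ge1$, a vector $v\in\cK_n$ is the kernel of an operator from $L^2(dx)$ to the $L^2$ space of the other variables. It is also the kernel of an operator from $L^2(dk_n)$ to the $L^2$ space of the other variables. Let $[v]$ be the larger of the two operator norms. Then
\begin{equation}\label{br}
[U(t)v]\lesssim[v],\qquad \|v\|_{\{n\}}\le\sqrt N\,[v],\qquad \|v\|_\infty\lesssim[v],\qquad [c^*v]\lesssim\|v\|_\infty .
\end{equation}
The first bound holds for $|t|\le TN$, and the third uses that the particle momentum is bounded. The last follows from Plancherel's theorem and also holds for $n=0$.

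Let $V_\sigma=\lambda\int_Je^{i\sigma s}U(-s)c^*U(s)\,ds$. In momentum space this operator acts by $(V_\sigma v)(q,\cdot,k)=V_\sigma(q+k,k)\,v(q+k,\cdot)$, where
\[
V_\sigma(p,k)=\lambda\eta(k)\int_Je^{is(\sigma+\epsilon(p,k)+\lambda^2\Sigma_\delta(p-k)-\lambda^2\Sigma_\delta(p))}ds,\qquad |V_\sigma(p,k)|\lesssim\lambda\eta(k)D(\epsilon+\sigma).
\]
The next lemma shows that the first emission entangles the particle strongly with the boson, and that later emissions preserve the resulting bound.

\begin{lemma}\label{first}
For $|\sigma|\le2\sigma_0$ we have $[V_\sigma\psi]\lesssim\lambda/t_0$. For $v\in\cK_n$ with $n\ge1$ we have $[V_\sigma v]\lesssim[v]$.
\end{lemma}

\begin{proof}
Test $V_\sigma v$ with a function $f(q)$ or $f(k)$. In both cases the squared norm of the result is at most $[v]^2\int|f|^2|V_\sigma(q+k,k)|^2dq\,dk$. The second claim thus follows from \eqref{dos2}.

For the first claim, expand the exponential containing $\Sigma_\delta$ into its power series. The function $(\Sigma_\delta(q)-\Sigma_\delta(q+k))^l\,\widehat\psi(q+k)$ is a superposition of plane waves in $(q,k)$ of total mass at most $C^{l+1}$. Multiplying a kernel by a plane wave does not change its operator norm. So it suffices to show that the operator
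\[
(\mathcal Tf)(q)=\int_{|k|\le\Lambda}\int_J(s/N)^l\,e^{is(\sigma+\omega(k)-k^2-2q\cdot k)}f(k)\,ds\,dk
\]
has norm $O(T^l/t_0)$. The substitution $y=2sk$ gives $\mathcal Tf=\int e^{-iqy}G(y)\,dy$, where, with $z$ from \eqref{z},
\[
|y|\,G(y)=\frac14\int_0^\Lambda\Big(\frac{1_J(s)(s/N)^l}{s}\Big)\Big|_{s=|y|/(2r)}\ e^{i|y|z(r)}f(r\hat y)\,dr .
\]
As a function of $r$, the bracket has supremum and total variation $O(T^l/t_0)$. Hence
\[
|y|\,|G(y)|\lesssim\frac{T^l}{t_0}\ \sup_{0<r_1<r_2\le\Lambda}\Big|\int_{r_1}^{r_2}e^{i|y|z(r)}f(r\hat y)\,dr\Big| .
\]
The Carleson-Hunt theorem states that the supremum of the partial Fourier integrals of a function is bounded in $L^2(\R)$ by a constant times its $L^2$ norm; see \cite{G}. We apply it after the monotone substitution $r\mapsto z(r)$. The squared $L^2(d|y|)$ norm of the supremum is then $\lesssim\int|f(r\hat y)|^2|z'|^{-1}dr\lesssim\int|f(r\hat y)|^2r^2dr$. Integration over $\hat y$ gives $\|G\|\lesssim T^lt_0^{-1}\|f\|$.
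\end{proof}

Next we bound the stimulated emission into a field with of order $N$ bosons. On $L^2(\R^3)\otimes\cF$ let $A=\int\eta_x(k)a(k)\,dk$ and $U'(t)=e^{-it(p^2+\lambda^2\Sigma_\delta-H_f)}$.

\begin{lemma}\label{stim}
Let $|\sigma|\le2\sigma_0$. For vectors $v$ and $F(s)$ with bounded particle momentum,
\begin{align}
\Big\|\lambda\int_Je^{i\sigma s}U'(-s)AU'(s)v\,ds\Big\|&\prec\|\cM^{1/2}v\|,\label{s1}\\
\|\lambda AU'(\cdot)v\|_{L^2(J)}&\prec\|\cM^{1/2}v\|,\label{s2}\\
\Big\|\lambda\int_JU'(-s)AF(s)\,ds\Big\|&\prec\|\cM^{1/2}F\|_{L^2(J)} .\label{s3}
\end{align}
\end{lemma}

\begin{proof}
Each operator lowers the boson number by one, so we may argue in one sector at a time.

\emph{Proof of \eqref{s1}.} The adjoint operator sends $f$ to $\int\overline{V(p,k)}\,a^*(k)f(p-k)\,dk$, with $V=V_\sigma$. By the commutation relations and Schwarz's inequality, the squared norm of this vector is at most
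\begin{equation}\label{exch}
\|f\|^2\sup_q\int|V(q+k,k)|^2dk+\la f,\cN f\ra\sup_{q,k'}\int|V(q+k,k)|\,|V(q+k,k')|\,dk .
\end{equation}
The first supremum is bounded by \eqref{dos2}. We split $V_\sigma$ into $O(\log N)$ pieces and show that the second supremum is $\prec\lambda^2$ for each piece. The first piece is the non-resonant part, where $|V|\lesssim\lambda$.

On the resonant part $|p|\gtrsim1$. Fix a small $\kappa>0$. For each $p$, divide the sphere into dyadic rings around $\pm p/|p|$, down to width $1/N$. Divide each ring into $O(\kappa^{-2})$ sets, such that any two directions in the same set satisfy $|\hat k-\hat k'|\le\kappa(|p\times\hat k|+1/N)$. These sets define the other pieces.

In \eqref{exch} we have $p=q+k$, so $p\times\hat k=q\times\hat k$. Put $\ell=|q\times\hat k'|$. If $\kappa|q|\le1/2$, the integrand is supported in the cone $|\hat k-\hat k'|\le2\kappa(\ell+1/N)$. For $\ell\le1/N$ this cone has volume $O(N^{-2})$, and the bound follows from $D\le N$.

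For $\ell>1/N$ choose coordinates with $\hat k'=e_3$, $q^1=\ell$ and $q^2=0$. The cone lies in the box $|k^1|,|k^2|\le4\kappa\Lambda\ell$, $|k^3|\le\Lambda$. If $\kappa$ is small, then on this box
\[
|\partial_{k^1}\epsilon(q+k,k)|=|(\omega^{-1}-2)k^1-2\ell|\ge\ell,\qquad \epsilon(q+k,k')=\text{const}-2|k'|k^3 .
\]
The integrations over $k^1$, $k^2$ and $k^3$ give the factors $\ell^{-1}\log N$, $\ell$ and $\log N$; for the last we use $|k'|\gtrsim1$. This proves \eqref{s1}.

\emph{Proof of \eqref{s2} and \eqref{s3}.} By a power series expansion we may drop $\Sigma_\delta$. Let $H'=p^2-H_f$. For a bounded operator $B$, Kato's inequality \cite{K} reads
\[
\int_\R e^{-2|t|/N}\|Be^{-itH'}v\|^2dt\le2\sup_E\big\|B\,\Im(H'-E-i/N)^{-1}B^*\big\|\,\|v\|^2 .
\]
It therefore suffices to show $\la A^*f,D(E-H')A^*f\ra\prec(N+n)\|f\|^2$ for $f$ with $n$ bosons and bounded particle momentum. The direct term is at most $N\|\eta\|^2\|f\|^2$. The exchange term is
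\[
n\int\overline{f(P+k;k,\mathbf k)}\ \mathcal G(k,k')\,f(P+k';k',\mathbf k)\,dk\,dk'\,dP\,d\mathbf k .
\]
Here $\mathbf k$ denotes the other $n-1$ bosons, $E'$ is $E$ plus their energy, and
\[
\mathcal G(k,k')=\eta(k)\eta(k')\,D\big(E'-(P+k+k')^2+\omega(k)+\omega(k')\big).
\]
We use Schur's test with the weight $D(|P+k|)$. For $r=|k'|$ we have $D(|P+k'|)\le D(|P|-r)$. The integral of $\mathcal G$ over the directions of $k'$ is $\prec\min(N,(r|P+k|)^{-1})$. Hence
\[
\int\mathcal G(k,k')D(|P+k'|)\,dk'\prec D(|P+k|)\int_0^\Lambda rD(|P|-r)\,dr\prec D(|P+k|).
\]
So $\|\mathcal G\|_{\rm op}\prec1$, which proves \eqref{s2}. Since $\|A^*v\|^2=\|Av\|^2+\|\eta\|^2\|v\|^2$, the bound \eqref{s2} also holds for $A^*$. Duality then gives \eqref{s3}.
\end{proof}

\begin{lemma}\label{key}
For $t\in J$ we have $\|u_n(t)\|_\infty\prec t_0^{-3/2}$ for $n\ge0$, and
\[
[u_n(t)]\prec\lambda/t_0,\qquad \|u_n(t)\|_*\prec1/t_0\qquad\text{for }n\ge1 .
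\]
\end{lemma}

\begin{proof}
Convolve $1_{[0,TN]}$ with a Schwartz function of integral one whose Fourier transform is supported in $[-\sigma_0,\sigma_0]$. This gives a decomposition
\[
1_{[0,TN]}(s)=\int_{|\sigma|\le\sigma_0}\theta_1(\sigma)e^{-i\sigma s}d\sigma+\theta_2(s),\qquad \|\theta_1\|_1\prec1,\quad \|\theta_2\|_1+\|\theta_2\|_\infty\lesssim1 .
\]
Let $F_n=\lambda c^*u_{n-1}$, and write $F^\sharp(\sigma)=\int_Je^{i\sigma s}U(-s)F(s)\,ds$. On $J$ we then have $u_n=u_n^<+u_n^>$, where
\begin{equation}\label{split}
u_n^<(t)=-i\int\theta_1(\sigma)e^{-i\sigma t}U(t)F_n^\sharp(\sigma)\,d\sigma,\qquad u_n^>(t)=-i\int_J\theta_2(t-s)U(t-s)F_n(s)\,ds .
\end{equation}

\emph{Step 1.} We claim that, for $s\in J$ and $|\sigma|\le\sigma_0$,
\begin{equation}\label{ind}
[F_n(s)]\prec\lambda t_0^{-3/2},\qquad [F_n^\sharp(\sigma)]\prec\lambda/t_0 .
\end{equation}
The functions $e^{-is\lambda^2\Sigma_\delta}\widehat\psi$ form a bounded set in $C_c^\infty$, so $\|u_0(s)\|_\infty\lesssim t_0^{-3/2}$. The case $n=1$ thus follows from \eqref{br} and Lemma \ref{first}.

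Assume \eqref{ind} for $n$. Then $[u_n^>]\prec\lambda t_0^{-3/2}$ and $[u_n]\prec\lambda/t_0$. Hence $\|u_n\|_\infty\prec\lambda/t_0\lesssim t_0^{-3/2}$, which gives the first bound for $n+1$. Furthermore,
\[
F_{n+1}^\sharp(\sigma)=-i\int\theta_1(\sigma')V_{\sigma-\sigma'}F_n^\sharp(\sigma')\,d\sigma'+(\lambda c^*u_n^>)^\sharp(\sigma).
\]
The first term is controlled by Lemma \ref{first}. By \eqref{br}, the second has $[\,\cdot\,]$-norm $\prec t_0\lambda^2t_0^{-3/2}\lesssim\lambda/t_0$. This proves \eqref{ind} and the first two claims of the lemma.

\emph{Step 2.} Fix $t$, $S$ and $\Theta$, and let $\Theta(s)=\exp\big(i(s-t)\sum_{j\in S}H_{f,j}\big)\Theta$. Contract the variables of $u_l(s)$ and $F_l(s)$ whose indices lie in $S$ with $\Theta(s)$, as in the definition of $C_S$. Call the results $u_l'(s)$ and $F_l'(s)$.

We have $e^{-is\omega(k)}a(k)e^{isH_f}=e^{isH_f}a(k)$. Contraction therefore turns $U$ into the propagator generated by
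\[
p^2+\lambda^2\Sigma_\delta+\sum_{j\le l,\ j\notin S}\omega(k_j)-\sum_{j\in S}H_{f,j}.
\]
With this propagator, \eqref{split} holds for the primed quantities, and $(F'_l)^\sharp$ is the contraction of $F_l^\sharp$ with $\Theta(0)$. Moreover, $F'_{l+1}=\lambda Au_l'$ if $l+1\in S$, with $A$ acting in $\cF_{l+1}$. Otherwise $F'_{l+1}=\lambda c^*u'_l$. Put
\[
Y_l(\Theta)=\sup_{|\sigma|\le\sigma_0}\|(F_l')^\sharp(\sigma)\|+\|F_l'\|_{L^2(J)} .
\]
For $i=\min S$, the bounds \eqref{br} and \eqref{ind} give $Y_i(\Theta)\prec t_0^{-1}\|\cM_i^{1/2}\Theta\|$.

Let $l\ge i$ and $l+1\in S$, and insert \eqref{split} into $\lambda Au_l'$. The contribution of $(u_l')^<$ to $Y_{l+1}$ is bounded by \eqref{s1} and \eqref{s2}. For the other part, Young's inequality gives $\|(u_l')^>\|_{L^2(J)}\lesssim Y_l$, and we apply \eqref{s3} and $\|\lambda Av\|\lesssim\|\cM^{1/2}v\|$. The operator $\cM_{l+1}$ commutes with all earlier operations. We conclude that $Y_{l+1}(\Theta)\prec Y_l(\cM_{l+1}^{1/2}\Theta)$.

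If $l+1\notin S$, the same bounds hold for $c^*$ without the weight. Indeed, the analogue of \eqref{s1} follows from \eqref{dos}, and the others follow from $\lambda^2|J|\le T$. So $Y_{l+1}(\Theta)\prec Y_l(\Theta)$ in this case. Finally, \eqref{split} gives $\|C_S(u_n(t),\Theta)\|=\|u_n'(t)\|\prec Y_n(\Theta)$.
\end{proof}

\section{Estimates on the time derivative}\label{timeder}

\subsection{Preliminary estimates}

The next lemma contains all the information on the environment that we need.

\begin{lemma}\label{mom}
If $\Xi$ lies in the spectral subspace $H_e\le\bar EN$, then for every $r\ge0$
\[
\|\cM^r\Xi\|^2+N^{-1}\sum_{j\ge2}\|\cM^r\nabla_j\Xi\|^2\le C_r\|\Xi\|^2 .
\]
\end{lemma}

\begin{proof}
Since $m>0$ and $\|\rho\|\le\|\eta\|$, we have $N\cM-\sum_{j\ge2}\Delta_j\lesssim H_e+CN$. Suppose that $\cM^r$ is bounded on the subspace uniformly in $N$. Let $M=\min(\cM,s)^r$ with $s\ge1$. Then $\|[H_e,M]\Xi\|\lesssim\|\cM^r\Xi\|$. Also $\|MH_e\Xi\|\lesssim N\|\Xi\|$, because $H_e\Xi$ lies in the same subspace. Hence $\la M\Xi,(H_e+CN)M\Xi\ra\lesssim N\|\Xi\|^2$. Letting $s\to\infty$ gives the gradient bound for $r$ and the moment bound for $r+\frac12$. The claim follows by induction.
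\end{proof}

We now use the position variable $y$ for the bosons. There $\eta_x$ becomes $\check\eta(y-x)$, and one radial integration by parts gives $|\check\eta(y)|\lesssim\la y\ra^{-2}$. Let
\[
\mu=N^{-1/200},\quad L=\mu^{-5},\quad w(y)=\la y/L\ra^{-4},\quad w_x=w(\cdot-x).
\]
Note that $|\partial^\alpha w|\lesssim L^{-|\alpha|}w$. The concentration of particles and of bosons in the environment is measured by
\[
\nu(y)=N^{-1}\sum_{j\ge2}w(y-x_j)\qquad\text{and}\qquad Q_x=N^{-1}\dG(w_x).
\]
They satisfy $\nu\le1$, $\int\nu\lesssim L^3$ and $\int Q_x^2\,dx\lesssim L^3\cM^2$. The cutoff for the emitted bosons is $\chi$, and the one for the particle is $\Pi_x$:
\[
\chi(y)=e^{-\nu(y)/\mu},\qquad \Pi_x=e^{-\nu(x)/\mu^4}G_x,\qquad G_x=e^{-Q_x/\mu}.
\]
Here $G_x=\Gamma(j_x)$ with $j_x=e^{-w_x/(\mu N)}$. All estimates below are made at fixed $x_2,\dots,x_N$, uniformly in these variables, and are then integrated.

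\begin{lemma}\label{cut}
We have
\begin{gather}
\|\chi\rho\|\lesssim\mu^{1/10},\label{c1}\\
\|(1-\chi)\eta_x\|+N\|(1-j_x^{\pm1})\rho\|\lesssim\nu(x)^{1/2}/\mu,\label{c2}\\
\|[\omega,\chi]\|_{\rm op}\lesssim\mu^2,\qquad \|[\omega,\chi]1_{|k|\le\Lambda}\|_{\rm HS}\lesssim L^{1/2}/\mu .\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
H\"older's inequality gives $|\rho(y)|^2\lesssim\nu(y)^{1/5}N^{-1}\sum_j\la y-x_j\ra^{-16/5}$. Together with $\chi^2\nu^{1/5}\lesssim\mu^{1/5}$ this proves \eqref{c1}.

For \eqref{c2} we use $1-\chi\le\nu/\mu$ and $N|1-j_x^{\pm1}|\lesssim w_x/\mu$. By Schwarz's inequality in $j$, both squared norms are $\lesssim\mu^{-2}N^{-1}\sum_j(w^2*|\check\eta|^2)(x-x_j)$. Splitting the convolution at half the distance shows that $w^2*|\check\eta|^2\lesssim w$.

Since $\omega$ is $1$-Lipschitz, the kernel of $[\omega,\chi]$ in momentum space is bounded by $|\widehat{\nabla\chi}(k-k')|$. The Hilbert-Schmidt norm in \eqref{c3} is thus $\lesssim\|\nabla\chi\|\lesssim L^{1/2}/\mu$. The operator norm is $\lesssim\|\widehat{\nabla\chi}\|_1\lesssim L^{-1}\|1-\chi(L\,\cdot)\|_{H^3}\lesssim L^{-1}\mu^{-3}$.
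\end{proof}

We call a family $Z_x=\zeta(x)P_xG_x^s$, with $0\le s\le1$, \emph{elementary} if $\zeta$ is a scalar function with $|\zeta|\lesssim\mu^{-8}$ and $P_x$ is one of the following:
\begin{itemize}
\item $\lambda a(f_x)$ or $\lambda a^*(f_x)$ with $f_x\in\hh$;
\item a product of at most two operators $N^{-1}\dG(B_x)$, where $B_x=\partial^\alpha w_x$ with $|\alpha|\le2$, or $B_x=N[\omega,j_x]j_x^{-1}$.
\end{itemize}
Let $|Z|_\infty$ and $|Z|_2$ be the best constants in
\[
\sup_x\|Z_x\Xi\|\le|Z|_\infty\|\cM^2\Xi\|,\qquad \int\|Z_x\Xi\|^2dx\le|Z|_2^2\|\cM^2\Xi\|^2 .
\]

\begin{lemma}\label{pull}
If $Z$ is elementary, $v\in\cK_n$ and $\Xi$ does not depend on $x$, then
\[
\|I(v,Z\Xi)\|\le C_n\Big(\int\|v(x)\|^2\|Z_x\Xi\|^2dx\Big)^{1/2}+C(|Z|_\infty+\lambda)\,\|v\|_*\,\|\cM^{n+2}\Xi\| .
\]
\end{lemma}

\begin{proof}
Suppose first that $P_x$ is not a creation operator. In \eqref{wick1}, the set $S=\emptyset$ gives the first term. For $S\ne\emptyset$ we move the annihilation operators to the right by
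\[
a(f)G_x^s=G_x^s\,a(j_x^sf),\qquad a(f)\dG(B_x)=\dG(B_x)a(f)+a(B_x^*f).
\]
Fourier expansion of $w$ and $j_0^{\pm s}-1$ shows that $j_x^s$ and $B_x^*$ are superpositions of operators $e^{i\xi x}B^{(\xi)}$, with $B^{(\xi)}$ independent of $x$ and bounded total norm. By Lemma \ref{norms}(a), applying them to a boson variable of $v(x)$ increases $\|v\|_S$ at most by a constant factor.

The term without commutators has $Z_x$ on the left. It is bounded by Lemma \ref{norms}(b), with the factor $|Z|_\infty$. Each other term has a factor $\mu^{-8}N^{-1}\le\lambda$ instead.

If $P_x=\lambda a^*(f_x)$, we regard $f_x$ as an additional boson variable in \eqref{wick1}. This leads to the same terms with $P_x$ replaced by $\lambda a(f_x)$ or by the scalar $\lambda\|f_x\|$. Both commute with the annihilation operators. Both are dominated by $P_x$, since $\|a^*(f)\Xi\|^2=\|a(f)\Xi\|^2+\|f\|^2\|\Xi\|^2$.
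\end{proof}

\begin{lemma}\label{Zs}
Each of the families
\begin{equation}\label{list}
\lambda a(\eta_x)\Pi_x,\quad \lambda a^*((1-\chi)\eta_x)\Pi_x,\quad \sqrt N[a(\rho)+a^*(\rho),\Pi_x],\quad [H_f,\Pi_x],\quad \nabla_x\Pi_x,\quad \Delta_x\Pi_x
\end{equation}
is a finite sum of elementary families with $|Z|_\infty\lesssim\mu^{1/2}$ and $|Z|_2\lesssim\mu^{-12}$.
\end{lemma}

\begin{proof}
Splitting $\check\eta$ at $|y|=L$ gives $\lambda^2a^*(\eta_x)a(\eta_x)\lesssim Q_x+L^{-1}\cM$. Since $Q_xG_x^2\le\mu$, the first family has $|Z|_\infty\lesssim\mu^{1/2}$. Moreover, $a(\eta_x)G_x=G_xa(j_x\eta_x)$, and $j_x\eta_x$ is the translate of a function with bounded Fourier transform. So $|Z|_2\lesssim1$ by Plancherel's theorem.

We have $[a(\rho),G_x]=a((1-j_x^{-1})\rho)G_x$ and $[a^*(\rho),G_x]=a^*((1-j_x)\rho)G_x$. By \eqref{c2}, the second and third families satisfy
\[
\|Z_x\Xi\|\lesssim\mu^{-1}\nu(x)^{1/2}e^{-\nu(x)/\mu^4}\|\cM^{1/2}\Xi\| .
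\]
Hence $|Z|_\infty\lesssim\mu$ and $|Z|_2\lesssim L^{3/2}/\mu$.

Next, $[H_f,G_x]=\dG([\omega,j_x]j_x^{-1})G_x$. The kernel bound used for \eqref{c3} gives $\|[\omega,j_x]\|_{\rm op}\lesssim(\mu NL)^{-1}$. Plancherel's theorem in $x$ gives $\int\|[\omega,j_x]f\|^2dx\le\|\nabla j_0\|^2\|f\|^2$. Thus $|Z|_\infty\lesssim\mu^4$ and $|Z|_2\lesssim L^{1/2}/\mu$.

Finally, every term of $\nabla\Pi_x$ and $\Delta\Pi_x$ is a multiplication operator. It is bounded by $CL^{-1}\min(1,\nu(x)/\mu^4+Q_x/\mu)$, which gives both estimates.
\end{proof}

\subsection{Proof of Proposition \ref{dec}}

Let $v_n=\chi^{\otimes n}u_n$ and define the trial state
\[
\Upsilon_t=\sum_{n=0}^{n_0}I(v_n(t),\Pi\,\Xi_t).
\]
By Lemma \ref{mom}, it lies in $\mathcal D(H_N)$ and is continuously differentiable in $t$. Lemmas \ref{norms}, \ref{key}, \ref{mom} and \ref{pull} yield two bounds. For elementary $Z$,
\begin{equation}\label{typeZ}
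\|I(v_n,Z\Xi_t)\|\prec|Z|_2\,t_0^{-3/2}+(|Z|_\infty+\lambda)/t_0 .
\end{equation}
If $v$ is obtained from $u_n$ by applying an operator $B$ to one boson and contractions to the others, then
\begin{equation}\label{typeB}
\|I(v,\Pi\,\Xi_t)\|+\|I(v,\Xi_t)\|\prec\big(\lambda\|B1_{|k|\le\Lambda}\|_{\rm HS}+\|B\|_{\rm op}\big)/t_0 .
\end{equation}
The bound \eqref{typeZ} also holds for $\nabla_xv_n$, because the particle momentum is bounded. Both bounds persist if further bounded multipliers act on single variables. Note also that $\mu^{-12}(t_0^{-1/2}+\lambda)\lesssim\mu$, because $t_0\ge N^{1/4}$.

The cutoffs change the state very little. Apply \eqref{typeZ} to
\[
1-\Pi_x=\int_0^1\big(\nu(x)/\mu^4+Q_x/\mu\big)\Pi_x^s\,ds,
\]
and apply \eqref{typeB} with $B=1-\chi$. This gives
\begin{equation}\label{close}
\Big\|\Upsilon_t-\sum_nI(u_n(t),\Xi_t)\Big\|\prec\mu^{-12}/t_0\lesssim\mu .
\end{equation}

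We now compute $(H_N-i\partial_t)\Upsilon_t$. We use $i\partial_tu_n=hu_n+\lambda c^*u_{n-1}$ and the identities
\begin{gather*}
a(f)I(v,\Xi)=I(v,a(f)\Xi)+\sum_iI(\la f|_iv,\Xi),\\
I(\chi^{\otimes(n+1)}c^*u_n,\Xi)=I(v_n,a^*(\chi\eta_x)\Xi).
\end{gather*}
After moving $H_e$ to the right, where it cancels $i\partial_t\Xi_t$, the following terms remain.

\begin{enumerate}
\item \emph{Absorption of a boson of the environment, emission into the excluded region, and commutators with $\Pi$.} These terms are $I(v_n,Z\Xi_t)$ or $I(\nabla v_n,Z\Xi_t)$ with $Z$ from \eqref{list}. By \eqref{typeZ} they are $\prec\mu^{1/2}/t_0$.

\item \emph{The commutator of $H_f$ with $\chi$.} Here \eqref{typeB} applies with $B=[\omega,\chi]$. By \eqref{c3} the result is $\prec\mu/t_0$.

\item \emph{The motion of the other particles.} Let $\mathcal J=e^{-\nu(x)/\mu^4}\prod_i\chi(y_i)$. The terms come from $-\sum_{j\ge2}(2\nabla_j\mathcal J\cdot\nabla_j+\Delta_j\mathcal J)$. Each summand of $N\nabla_j\mathcal J/\mathcal J$ and of $N\Delta_j\mathcal J/\mathcal J$ is a product of one or two functions of a single variable $x$ or $y_i$. Each of these functions has supremum $\lesssim(\mu^4L)^{-1}=\mu$ and $L^2$ norm $\lesssim\mu^{-12}$. We apply \eqref{typeZ} or \eqref{typeB}, with $\nabla_j\Xi_t$ in place of $\Xi_t$ where needed. Lemma \ref{mom} gives $N^{-1}\sum_j\|\cM^r\nabla_j\Xi_t\|\lesssim1$, so the sum is $\prec\mu/t_0$.

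\item \emph{Absorption of an emitted boson by the other particles.} These terms are $\sqrt N\,I(\la\rho|_iv_n,\Pi\,\Xi_t)$. By Lemmas \ref{pull} and \ref{norms}(c) they are $\lesssim\|\chi\rho\|\,\|u_n\|_*$. By \eqref{c1} this is $\prec\mu^{1/10}/t_0$.

\item \emph{The effect of $\chi$ on reabsorption by the tagged particle.} These terms are $-\lambda I(v,\Pi\,\Xi_t)$ with $v(x)=\chi^{\otimes(n-1)}\la(1-\chi)\eta_x|_iu_n(x)$. We have $\|v\|\lesssim\mu^{-12}\|u_n\|_\infty$ by \eqref{c2}, and $\|v\|_*\lesssim\|u_n\|_*$. So they are $\prec\lambda/t_0$.

\item \emph{Emission from the last amplitude.} This term is $I(v_{n_0},Z\Xi_t)$ with $Z_x=\lambda a^*(\chi\eta_x)\Pi_x$. The first two families in \eqref{list} and the commutation relations give $|Z|_\infty\lesssim\mu^{1/2}$. By Lemmas \ref{pull} and \ref{ladder}(a), the term is $\prec N^{-2}+\mu^{1/2}/t_0$.

\item \emph{Reabsorption minus self-energy.} With $u_{n_0+1}=0$, these terms are $I(\chi^{\otimes n}r_n,\Pi\,\Xi_t)$, where $r_n=\lambda\sum_ic_iu_{n+1}-\lambda^2\Sigma_\delta(p)u_n$. We have $\|r_n\|_*\prec\lambda/t_0$. By Lemma \ref{pull} their norm is at most $C_0\|r_n\|$ plus a quantity $\prec\lambda/t_0$. Lemma \ref{ladder} with $g=1$ gives $\int_J\|r_n\|\,dt\le(C_0\delta+o(1))\sqrt{t_1/N}$.
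\end{enumerate}

Since $|J|\le bt_0$ and $\mu^{1/10}=N^{-1/2000}$, we obtain
\[
\int_J\|(H_N-i\partial_t)\Upsilon_t\|\,dt\le CN^{-1/3000}+\big(C_0\delta+o(1)\big)\sqrt{t_1/N}.
\]
Duhamel's formula and \eqref{close}, used at $t_0$ and at $t_1$, complete the proof. \qed

\section{Initial states}\label{initial}

By \cite[Lemma 9.2]{LP}, the state $\varphi_0^{\otimes N}\otimes W(\sqrt N\alpha_0)\Omega$ lies in the required domain and has $\beta(0)=0$. Its energy is $N\mathcal E$, so it is admissible. Scattering solutions are obtained by the standard method of solving from infinity; see \cite{GV} for the more difficult massless problem.

\begin{lemma}
Let $\varphi_+$ be a normalized Schwartz function, and let $\alpha_+\in C_c^\infty(\R^3)$ vanish near $|k|=\Lambda$. Then some solution of \eqref{SKG} in $H^2\oplus L^2_1$ scatters in energy to $(\varphi_+,\alpha_+)$.
\end{lemma}

\begin{proof}
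Write $\varphi_t=e^{it\Delta}\varphi_++\varphi'_t$ and $\alpha_t=e^{-it\omega}\alpha_++\alpha'_t$. Both $e^{it\Delta}\varphi_+$ and $\Phi_{e^{-it\omega}\alpha_+}$ are $O(t^{-3/2})$ in $W^{2,\infty}$. The cutoff gives $\|\Phi_{\alpha'}\|_{H^2}\lesssim\|\alpha'\|$ and $\|\int f(x)\eta_x\,dx\|_{L^2_1}\lesssim\|f\|$. We solve the Duhamel equations from infinity on the set of pairs that satisfy, for all $t\ge t_*$,
\[
\|\varphi'\|_{L^\infty(t,\infty;H^2)}+\|\varphi'\|_{L^{8/3}(t,\infty;W^{2,4})}+\|\alpha'\|_{L^\infty(t,\infty;L^2_1)}\le t^{-2/5}.
\]
In $L^1(t,\infty;H^2\oplus L^2_1)$, the source terms are $O(t^{-1/2})$ and the linear terms are $O(t^{-9/10})$. On $[t,2t]$, H\"older's inequality bounds the quadratic terms by
\[
\|\Phi_{\alpha'}\varphi'\|_{L^{8/5}W^{2,4/3}}+\||\varphi'|^2\|_{L^1L^2}\lesssim t^{1/4-4/5}.
\]
All three exponents are smaller than $-2/5$, and differences obey the corresponding estimates. By the Strichartz inequalities and dyadic summation, the Duhamel map is a contraction for large $t_*$. Global well-posedness extends the solution to $t=0$.
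\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $T>\max(1,\tau)$ and $0<\kappa<1$. We choose $\psi$, a time $t_*$, and the numbers $\bar E$, $\delta$, $\tau_0$ in this order, and then let $N\to\infty$. First choose $\psi$ with $\|\psi-\varphi_+\|\le\kappa$.

\emph{Times up to $t_*$.} Let $\Xi'$ be the partial inner product of $\Psi_{N,t_*}$ with $\varphi_{t_*}$ in the first particle. By \eqref{LPbound}, $\|\Psi_{N,t_*}-\varphi_{t_*}\otimes\Xi'\|^2=\beta^a(t_*)\to0$. By energy conservation, the free Hamiltonian has expectation $O(N)$ in $\Psi_{N,t}$, uniformly in $t$. The same therefore holds for the positive operator $H_e+CN$ in $\Xi'$. Put
\[
\Xi_t=e^{-i(t-t_*)H_e}\,1_{H_e\le\bar EN}\,\Xi' .
\]
Then $\|\Xi_{t_*}-\Xi'\|^2\le C/\bar E$ and $\la\Xi_t,\cN\Xi_t\ra\le CN$, with $C$ independent of $t_*$ and $\bar E$. For large $t_*$, $\bar E$ and $N$ we get
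\[
\|\Psi_{N,t_*}-e^{it_*\Delta}\psi\otimes\Xi_{t_*}\|\le d_++3\kappa,\qquad 1-\kappa\le\|\Xi_t\|\le1 .
\]

\emph{Times up to $N^{1/4}$.} Plancherel's theorem gives $\int\|a(\eta_x)\Xi_t\|^2dx\le CN$. Hence
\begin{equation}\label{cook}
\big\|\lambda\big(a(\eta_x)+a^*(\eta_x)\big)\,e^{it\Delta}\psi\otimes\Xi_t\big\|\le C\big(\|e^{it\Delta}\psi\|_\infty+\lambda\big).
\end{equation}
The integral over $[t_*,N^{1/4}]$ is at most $\kappa+o(1)$ if $t_*$ is large. On this interval $e^{it\Delta}\psi-U(t)\psi=o(1)$.

\emph{Times up to $\tau_0N$.} Let $N^{1/4}\le t\le\tau_0N$. Divide $[N^{1/4},t]$ at the points $2^jN^{1/4}$, and apply Proposition \ref{dec} with $b=2$ on each of these $O(\log N)$ intervals. At the end of each interval we discard the terms with $n\ge1$. By Lemmas \ref{norms}, \ref{wick}, \ref{ladder}, \ref{key} and \ref{mom}, their norm is $\lesssim\sqrt{t_1/N}+N^{-1/5}$. The errors add up to $C\sqrt{\tau_0}+o(1)$, with $C$ independent of $\tau_0$. For small $\tau_0$ we obtain
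\begin{equation}\label{early}
\sup_{t_*\le t\le\tau_0N}\|\Psi_{N,t}-U(t)\psi\otimes\Xi_t\|\le d_++5\kappa+o(1).
\end{equation}
For any two vectors, $\Tr\big||u\ra\la u|-|v\ra\la v|\big|\le(\|u\|+\|v\|)\|u-v\|$. If $\tau=0$, then $U(t_N)\psi-e^{it_N\Delta}\psi\to0$ and $(e^{-i\xi x/N}-1)e^{it_N\Delta}\psi\to0$. In this case \eqref{early} gives \eqref{main1} and \eqref{main2} up to $O(\kappa)$.

\emph{The kinetic scale.} Let $\tau>0$ and take $\tau_0<\tau$. We apply Proposition \ref{dec} on $[\tau_0N,t_N]$ with $b=\max(2,T/\tau_0)$. The constant $C_0$ depends on neither $b$ nor $\delta$, so we may assume $C_0\delta\sqrt T\le\kappa$. Then
\[
\Big\|\Psi_{N,t_N}-\sum_nI(u_n(t_N),\Xi_{t_N})\Big\|\le d_++6\kappa+o(1),
\]
and the sum has norm at most $1+\kappa+o(1)$. Let $\gamma_n$ be the reduced density matrix of $I(u_n(t_N),\Omega)$. By Lemmas \ref{wick} and \ref{key},
\[
\Tr\Big|\gamma_{N,t_N}-\sum_n\gamma_n\Big|\le2d_++O(\kappa)+o(1).
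\]
For $n\ge1$ we have $\|\gamma_n\|_{\rm op}\lesssim[u_n]^2\to0$. Moreover, $\gamma_0=|u_0\ra\la u_0|$ and $\|u_0(t_N)-\phi_N\|\le\kappa+T\delta+o(1)$. For small $\delta$ this proves \eqref{main1} up to $O(\kappa)$.

As $\delta,\tau_0\to0$, the limit in Lemma \ref{kin} tends to $\int|\widehat\psi|^2e^{\tau(2i\xi\cdot p-R+K)}g\,dp$. By the Feynman-Kac formula for the jump process, this is $\int e^{i\xi X}g\,df_\tau$ with $\psi$ in place of $\varphi_+$ in \eqref{Boltz}. This replacement changes $f_\tau$ by at most $2\kappa$ in total variation. So \eqref{main2} also holds up to $O(\kappa)$. Finally we let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Bounded sequences of times are covered by \eqref{LPbound}. By passing to subsequences, we may assume that $t_N\to\infty$ and $t_N/N\to\tau$.

(a) By \eqref{main1}, $\beta^a(t_N)\to1-|\la\varphi_+,e^{-i\tau\Sigma(p)}\varphi_+\ra|^2$. This vanishes for $\tau=0$. For $\tau>0$ it can vanish only if $e^{-i\tau\Sigma}$ is a constant of modulus one on a set of positive measure. On $|p|>p_c$ the modulus is less than one. On $|p|<p_c$,
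\[
\Sigma(p)=-\int\frac{\eta(k)^2\,(k^2+\omega(k))}{(k^2+\omega(k))^2-4(p\cdot k)^2}\,dk
\]
is strictly decreasing in $|p|$. So no such set exists, and (a) follows from \eqref{LPbound}.

(b) Let $\tau=0$, and write $\la\cdot\ra$ for the expectation in $\Psi_{N,t_N}$. By (a), this state is close in norm to a vector $e^{it_N\Delta}\psi\otimes\Xi$ with $\la\Xi,\cN\Xi\ra=O(N)$. The estimate \eqref{cook} then shows that the interaction energy per particle tends to zero. In the same way $\la\varphi_t,\Phi_{\alpha_t}\varphi_t\ra\to0$, so $\mathcal E=\|\nabla\varphi_+\|^2+\|\omega^{1/2}\alpha_+\|^2$. By \eqref{main2}, $\liminf\la p^2\ra\ge\|\nabla\varphi_+\|^2$. Energy conservation therefore gives
\[
\limsup N^{-1}\la H_f\ra\le\|\omega^{1/2}\alpha_+\|^2 .
\]

Let $f\in C_c^\infty$ vanish near $|k|=\Lambda$, and let $f_t=e^{-it\omega}f$. By stationary phase,
\[
\big|\partial_t\,\lambda\la\Psi_{N,t},a(f_t)\Psi_{N,t}\ra\big|\le\sup_x|\la f_t,\eta_x\ra|\le Ct^{-3/2}.
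\]
Together with \eqref{LPbound} at a large fixed time, this gives $\lambda\la a(f_{t_N})\ra\to\la f,\alpha_+\ra$. Since $|\lambda\la a(f)\ra|\le C\|\omega^{-1/2}f\|$, a density argument yields $\lambda\la a(\omega\alpha_{t_N})\ra\to\|\omega^{1/2}\alpha_+\|^2$. Consequently
\[
m\,\beta^b(t_N)\le N^{-1}\la H_f\ra-2\lambda\Re\la a(\omega\alpha_{t_N})\ra+\|\omega^{1/2}\alpha_{t_N}\|^2\le o(1).
\]
This holds for every sequence of times that is $o(N)$, which proves (b).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AF1} Z. Ammari, M. Falconi, Wigner measures approach to the classical limit of the Nelson model: convergence of dynamics and ground state energy, J. Stat. Phys. 157 (2014).
\bibitem{AF2} Z. Ammari, M. Falconi, Bohr's correspondence principle for the renormalized Nelson model, SIAM J. Math. Anal. 49 (2017).
\bibitem{AFO} Z. Ammari, M. Falconi, M. Olivieri, Semiclassical analysis of quantum asymptotic fields in the Yukawa theory, arXiv:2111.03352.
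\bibitem{BH} I. Bejenaru, S. Herr, Convolutions of singular measures and applications to the Zakharov system, J. Funct. Anal. 261 (2011).
\bibitem{BBM} N. Benedikter, C. Boccato, U. Morellini, Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime, arXiv:2611.23493.
\bibitem{B} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, Geom. Funct. Anal. 3 (1993).
\bibitem{CM} E. C\'ardenas, D. Mitrouskas, Radiative corrections to the dynamics of a tracer particle coupled to a Bose scalar field, arXiv:2405.05251.
\bibitem{ChM} T. Chen, A. Mezher, Trapped bosons in mean field QED, nonlinear resonance cascades and dynamical BEC formation, arXiv:2604.11756; see also arXiv:2610.17923.
\bibitem{DG} J. Derezi\'nski, C. G\'erard, Asymptotic completeness in quantum field theory. Massive Pauli-Fierz Hamiltonians, Rev. Math. Phys. 11 (1999).
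\bibitem{DL} C. Dietze, J. Lee, Uniform in time convergence to Bose-Einstein condensation for a weakly interacting Bose gas with an external potential, in: Quantum Mathematics II, Springer (2023).
\bibitem{E} L. Erd\H os, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002).
\bibitem{EY} L. Erd\H os, H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. 53 (2000).
\bibitem{F} M. Falconi, Classical limit of the Nelson model with cutoff, J. Math. Phys. 54 (2013).
\bibitem{FLLM} M. Falconi, J. Lampart, N. Leopold, D. Mitrouskas, Renormalized Bogoliubov theory for the Nelson model, arXiv:2305.06722.
\bibitem{FLMP} M. Falconi, N. Leopold, D. Mitrouskas, S. Petrat, Bogoliubov dynamics and higher-order corrections for the regularized Nelson model, arXiv:2110.00458.
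\bibitem{GV} J. Ginibre, G. Velo, Long range scattering for the Wave-Schr\"odinger system with large wave data and small Schr\"odinger data, arXiv:math/0406608.
\bibitem{G} L. Grafakos, Modern Fourier Analysis, 3rd ed., Springer (2014), Chapter 6.
\bibitem{HS} M. H\"ubner, H. Spohn, Radiative decay: nonperturbative approaches, Rev. Math. Phys. 7 (1995).
\bibitem{K} T. Kato, Wave operators and similarity for some non-selfadjoint operators, Math. Ann. 162 (1966).
\bibitem{LP} N. Leopold, P. Pickl, Mean-field limits of particles in interaction with quantized radiation fields, arXiv:1806.10843.
\bibitem{LP2} N. Leopold, P. Pickl, Derivation of the Maxwell-Schr\"odinger equations from the Pauli-Fierz Hamiltonian, arXiv:1609.01545.
\bibitem{NRS} P. T. Nam, S. Rademacher, A. Soffer, Dispersive estimates and long-time validity for Bogoliubov dynamics of interacting Bose gases, arXiv:2511.12748.
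\bibitem{S} H. Spohn, Derivation of the transport equation for electrons moving through random impurities, J. Stat. Phys. 17 (1977).
\end{thebibliography}

\end{document}
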